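\documentclass[reqno]{amsart}

\usepackage{amssymb,enumerate}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand\R{{\mathbb R}}
\newcommand\C{{\mathbb C}}
\newcommand\Z{{\mathbb Z}}
\newcommand\T{{\mathbb T}}
\newcommand\Loc{{\mathrm{loc}}}
\newcommand\Md{{\mathcal M}}
\newcommand\Ad{{\mathcal A}}
\newcommand\Ens{{\mathcal E}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Nonuniqueness for the Ginzburg--Landau equation]{Nonuniqueness of finite-energy solutions of the complex Ginzburg--Landau equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the complex Ginzburg--Landau equation
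$u_t=(1+i\nu)\Delta u-(1+i\mu)|u|^\alpha u+\kappa u$ on $\R^N$, on the torus, or on a bounded domain with Dirichlet boundary conditions. Every initial value in $L^2$ gives rise to a global weak solution, which is known to be unique if $\alpha\le 4/N$ or if $|\mu|$ is small. We prove that for every $N\ge1$, $\alpha>4/N$ and $\nu,\kappa\in\R$, uniqueness fails for a dense set of initial values in $L^2$ as soon as $|\mu|\ge K(N,\alpha)(1+\nu^2)^{3/2}$. This includes the cubic equation in dimension three. For $\alpha>2/N$ we also obtain nonuniqueness in $L^q$ for all $1\le q<N\alpha/2$.

The proof constructs two self-similar solutions with the same initial value and then localizes them. It uses no spectral hypothesis and no numerical computation.
\end{abstract}

\maketitle

\section{Introduction}

This paper is devoted to the question of uniqueness for the complex Ginzburg--Landau equation
\begin{equation}\label{CGL}
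\begin{cases}
u_t=(1+i\nu)\Delta u-(1+i\mu)|u|^\alpha u+\kappa u\\
u(0,\cdot)=u_0
\end{cases}
\end{equation}
where $u=u(t,x)\in\C$, $t\ge0$, $x\in\Omega$, $\alpha>0$ and $\nu,\mu,\kappa\in\R$. Throughout, $\Omega$ is either $\R^N$, or the torus $\T^N=\R^N/\Z^N$, or a bounded smooth domain of $\R^N$, in which case Dirichlet boundary conditions are imposed. For the physical background, see~\cite{AK}.

Solutions of~\eqref{CGL} formally satisfy the energy identity
\begin{equation}\label{energy}
\frac12\|u(t)\|_{L^2}^2+\int_\tau^t\bigl(\|\nabla u\|_{L^2}^2+\|u\|_{L^{\alpha+2}}^{\alpha+2}\bigr)
=\frac12\|u(\tau)\|_{L^2}^2+\kappa\int_\tau^t\|u\|_{L^2}^2 ,
\end{equation}
and this leads to a theory parallel to that of Leray for the Navier--Stokes equations. Every $u_0\in L^2(\Omega)$ gives rise to at least one global weak solution. See Doering, Gibbon and Levermore~\cite{DGL} for the torus, Ginibre and Velo~\cite{GV1} for $\R^N$, and Chepyzhov and Vishik~\cite{CV} for bounded domains. The solution is unique if $\alpha\le\frac4N$. It is also unique if $|\mu|\le\frac{2\sqrt{\alpha+1}}{\alpha}$, since the nonlinearity is then monotone. See~\cite{GV1,OY}. These works leave uniqueness open in the remaining cases, the best known of which is the cubic equation in dimension three with $|\mu|>\sqrt3$. For this reason, the long-time dynamics has been studied by means of trajectory attractors, which do not require uniqueness~\cite{CV,VC}.

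Dahne and \v Sver\'ak~\cite{DS} have recently obtained nonuniqueness for the equation
\begin{equation}\label{DSeq}
iu_t+(1-i\epsilon)\Delta u+(1+i\delta)|u|^2u=0\quad\text{on }\R^3
\end{equation}
when $\delta=0$ and $\epsilon$ is close to $0.1681$. They show, by a computer-assisted proof, that one of the self-similar blowing-up solutions of~\cite{PS,DF} can be continued in more than one way. Their initial value is smooth, but it decays like $|x|^{-1}$, so the solutions have infinite energy. Moreover, the condition $\delta=0$ means that the nonlinear damping term of~\eqref{CGL} is absent.

Our aim is to answer the uniqueness question for~\eqref{CGL} itself, in the class of finite-energy weak solutions. The answer is negative in every dimension, for every power $\alpha>\frac4N$ and for every $\nu$, provided $|\mu|$ is large.

We first make precise what is meant by a solution. Let $V=H^1_0(\Omega)$ if $\Omega$ is a bounded domain and $V=H^1(\Omega)$ otherwise. A \emph{global weak solution} of~\eqref{CGL} is a function
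\[
u\in C([0,\infty),L^2(\Omega))\cap L^2_\Loc([0,\infty),V)\cap L^{\alpha+2}_\Loc([0,\infty),L^{\alpha+2}(\Omega))
\]
which satisfies the equation in the sense of distributions, with $u(0)=u_0$. Existence is often stated with weak continuity in $L^2$ and an energy inequality. However, $u_t$ is locally in the dual of $L^2(V)\cap L^{\alpha+2}(L^{\alpha+2})$, so that strong continuity and~\eqref{energy} are automatic (see~\cite[Chapter~II]{CV}).

Next, let $S_\Omega(t)=e^{(1+i\nu)t\Delta}$ be the linear semigroup on $\Omega$, with the relevant boundary conditions. A \emph{regular solution} on $(0,T]$ is a function $u$ which is bounded on $[\tau,T]\times\Omega$ for every $\tau>0$ and satisfies
\begin{equation}\label{mild}
u(t)=S_\Omega(t-\tau)u(\tau)+\int_\tau^tS_\Omega(t-s)\bigl[\kappa u-(1+i\mu)|u|^\alpha u\bigr](s)\,ds
\end{equation}
for $0<\tau<t\le T$. By parabolic regularity, it is a classical solution in $(0,T)\times\Omega$.

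\begin{thm}\label{T1}
Let $N\ge1$ and $\alpha>\frac4N$. There is a constant $K=K(N,\alpha)$ such that if
\begin{equation}\label{cond}
|\mu|\ge K(1+\nu^2)^{\frac32},
\end{equation}
then for every $\kappa\in\R$ and every $\Omega$ as above, the set of $u_0\in L^2(\Omega)$ for which~\eqref{CGL} has at least two distinct global weak solutions is dense in $L^2(\Omega)$.
\end{thm}

In particular, given $N,\alpha,\nu,\kappa$ and $\Omega$, weak solutions are unique for all $\mu$ and all $u_0\in L^2(\Omega)$ if and only if $\alpha\le\frac4N$. Theorem~\ref{T1} is deduced from the following local result, which describes the initial values and shows how the two solutions differ.

\begin{thm}\label{T2}
Let $N\ge1$ and $\alpha>\frac2N$. There is a constant $K=K(N,\alpha)$ such that if~\eqref{cond} holds, then there exist $c>0$, $\omega\in\R$ and $0<\ell_1<\ell_2$ with the following property. Let $\kappa\in\R$, $x_0\in\Omega$, $1\le q<\frac{N\alpha}2$, and let $u_0\in L^q(\Omega)$ satisfy
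\begin{enumerate}[{\rm (i)}]
\item $u_0(x)=c\,|x-x_0|^{-\frac2\alpha-i\omega}$ in some ball centered at $x_0$;
\item $u_0$ is bounded outside this ball.
\end{enumerate}
Then there exist $T>0$ and two regular solutions $u^1,u^2\in C([0,T],L^q(\Omega))$ such that $u^1(0)=u^2(0)=u_0$ and
\begin{equation}\label{sep}
t^{\frac1\alpha}|u^j(t,x_0)|\mathop{\longrightarrow}_{t\downarrow0}\ell_j,\qquad j=1,2.
\end{equation}
\end{thm}

The use of self-similar solutions to prove nonuniqueness goes back to Haraux and Weissler~\cite{HW} for the nonlinear heat equation. For the Navier--Stokes equations, Jia and \v Sver\'ak~\cite{JS} proposed to truncate self-similar solutions in order to reach the energy class, under spectral assumptions; see also the computer-assisted work~\cite{HWY}. The usual difficulty is to find either an unstable self-similar solution or two such solutions with the same initial value.

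We obtain two solutions by a connectedness argument. The main observation is that the energy identity for the profile equation does not contain $\mu$. This gives bounds on profiles which are uniform in $\mu$. For large $|\mu|$, they force the modulus of a suitably normalized profile to avoid the value $\frac12$ at a certain radius. The profiles therefore fall into two separate classes. The branch issuing from zero stays in the first class, and yet it reaches initial values of every amplitude. A profile of the second class is found near an explicit spatially constant solution. Its initial value is thus attained twice.

Two further steps are needed. The term $\kappa u$ destroys scale invariance, and we restore it by a Lyapunov--Perron argument similar to those in~\cite{JS,HWY,DS}. We then transfer the solutions to $\Omega$ by the method of Cazenave, Dickstein, Naumkin and Weissler~\cite{CDNW}, in which a scale-critical potential of arbitrary size is absorbed by a weight vanishing to high order at the singular point.

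Our results do not give the whole picture. The range of $|\mu|$ between $\frac{2\sqrt{\alpha+1}}\alpha$ and $K(1+\nu^2)^{3/2}$ remains open, and we have not tried to optimize $K$. In the notation of~\eqref{DSeq} one has, after rescaling, $\nu=1/\epsilon$ and $\mu=-1/\delta$. Thus we cover every $\epsilon>0$ and all sufficiently small $\delta>0$, but not $\delta=0$. Finally, in contrast with~\cite{DS}, our initial values are singular at one point. This cannot be avoided in the generality of Theorem~\ref{T1}, see Remark~\ref{R1}.

The two self-similar solutions are constructed in Section~\ref{sSS}. Section~\ref{sK} deals with the term $\kappa u$ and Section~\ref{sLoc} with localization. Theorems~\ref{T1} and~\ref{T2} are proved in Section~\ref{sNU}. Appendix~\ref{sA} contains the estimates of the linear semigroup that we use. From now on, we write
\[
a=1+i\nu,\qquad b=1+i\mu,\qquad\gamma=\frac1\alpha,\qquad g(\xi)=|\xi|^\alpha\xi ,
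\]
and $g'(\xi)$ denotes the $\R$-linear differential of the $C^1$ map $g:\C\to\C$.

\section{Self-similar solutions}\label{sSS}

In this section $\alpha>0$ is arbitrary, $\kappa=0$ and $\Omega=\R^N$. Given $\eta\in\R$, we set $\lambda=\gamma(b+i\eta)$, so that $\re\lambda=\gamma$. As in~\cite{PS,DS}, we combine scaling with a rotation of the phase, and look for solutions of the form
\begin{equation}\label{ss}
U(t,x)=\gamma^\gamma\,t^{-\lambda}f\Bigl(\frac{|x|}{\sqrt t}\Bigr).
\end{equation}
The equation for $f$ is
\begin{equation}\label{ode}
a\Bigl(f''+\frac{N-1}rf'\Bigr)+\frac r2f'+\gamma\bigl[b(1-|f|^\alpha)+i\eta\bigr]f=0,\qquad f'(0)=0,
\end{equation}
and the solution with $f(0)=s$ is characterized by
\[
f(r)=s+\frac1a\int_0^r\sigma^{1-N}e^{-\frac{\sigma^2}{4a}}\int_0^\sigma\tau^{N-1}e^{\frac{\tau^2}{4a}}\bigl[\gamma b\,g(f)-\lambda f\bigr](\tau)\,d\tau\,d\sigma .
\]
Hence for every $s\ge0$ there is a unique maximal $C^2$ solution $f_s$, which can be continued as long as it remains bounded. It is a $C^1$ function of $(s,\eta)$ with values in $C^1([0,R])$, for every $R$ in its interval of existence. To a solution $f$ we associate
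\begin{equation}\label{vyz}
v=r^{2\lambda}f,\qquad y=r^{2\lambda+1}f',\qquad z=rv'=2\lambda v+y.
\end{equation}

\begin{defn}
A profile is a solution of~\eqref{ode} on $[0,\infty)$ for which $v$ and $z$ are bounded on $[1,\infty)$.
\end{defn}

We show in Lemma~\ref{Ltail} that every profile has a limit $L(f)=\lim_{r\to\infty}v(r)$. The corresponding solution~\eqref{ss} therefore satisfies
\begin{gather}
|U|\le C(t+|x|^2)^{-\gamma},\qquad|\nabla U|\le C(t+|x|^2)^{-\gamma-\frac12},\label{Ubd}\\
U(t,x)\mathop{\longrightarrow}_{t\downarrow0}\gamma^\gamma L(f)\,|x|^{-2\lambda}\quad\text{for }x\ne0.\label{Uinit}
\end{gather}
The object of this section is to prove the following.

\begin{thm}\label{Tss}
Let $N\ge1$ and $\alpha>0$. There exists $K=K(N,\alpha)$ such that if~\eqref{cond} holds, then for some $\eta\in[-1,1]$ equation~\eqref{ode} has two profiles $f^1,f^2$ with
\[
L(f^1)=L(f^2)>0\qquad\text{and}\qquad0<|f^1(0)|<|f^2(0)|.
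\]
\end{thm}

The proof rests on five lemmas. Given a solution $f$ of~\eqref{ode}, let
\[
F(r)=r^{N-1}\Bigl(\re(af'\overline f)+\frac r4|f|^2\Bigr).
\]
Multiplying~\eqref{ode} by $\overline f$, taking the real part and using $\re a=\re b=1$, we find
\begin{equation}\label{flux}
F'=r^{N-1}\Bigl(|f'|^2+\gamma|f|^{\alpha+2}+\Bigl(\frac N4-\gamma\Bigr)|f|^2\Bigr),\qquad F(0)=0.
\end{equation}
Neither $\mu$ nor $\eta$ appears in~\eqref{flux}. We first deduce a universal bound of Keller--Osserman type.

\begin{lem}\label{LKO}
There exists $C=C(N,\alpha)$ such that every solution of~\eqref{ode} on $[0,\infty)$ satisfies
\[
\int_0^Rr^{N-1}\bigl(|f'|^2+|f|^{\alpha+2}\bigr)\,dr\le CR^N\qquad\text{for all }R\ge|a|.
\]
\end{lem}

\begin{proof}
Let $k=2+\frac4\alpha$ and $\chi(r)=\min\{1,2-\frac rR\}$ for $0\le r\le2R$. Since $|a|\le R$,
\[
\int_0^{2R}\chi^kF'=\frac kR\int_R^{2R}\chi^{k-1}F\le k\int_R^{2R}r^{N-1}\chi^{k-1}\Bigl(|f|\,|f'|+\frac12|f|^2\Bigr).
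\]
We have $k\chi^{k-1}|f|\,|f'|\le\frac12\chi^k|f'|^2+\frac{k^2}2\chi^{k-2}|f|^2$, so that~\eqref{flux} yields
\[
\int_0^{2R}r^{N-1}\chi^k\Bigl(\frac12|f'|^2+\gamma|f|^{\alpha+2}\Bigr)\le C\int_0^{2R}r^{N-1}\chi^{k-2}|f|^2 .
\]
By the choice of $k$, $\chi^{k-2}|f|^2=(\chi^k|f|^{\alpha+2})^{\frac2{\alpha+2}}$, and we conclude by Young's inequality.
\end{proof}

The next lemma separates the global solutions of~\eqref{ode} into two classes. It is the only place where~\eqref{cond} is used.

\begin{lem}\label{Lgap}
There exists $K=K(N,\alpha)$ such that if~\eqref{cond} holds and $|\eta|\le1$, then every solution of~\eqref{ode} on $[0,\infty)$ satisfies $|f(\rho)|\ne\frac12$, where $\rho=|a|$.
\end{lem}

\begin{proof}
Suppose $|f(\rho)|=\frac12$. By Lemma~\ref{LKO} with $R=2\rho$, there is $C_0=C_0(N,\alpha)\ge1$ such that $\int_\rho^{2\rho}|f'|^2\,dr\le C_0\rho$. Let $\Gamma(\xi)=(1-|\xi|^\alpha)\xi$ and $c_0=\frac14(1-2^{-\alpha})$, so that $|\Gamma(f(\rho))|=2c_0$. Choose $\varepsilon=\varepsilon(\alpha)\in(0,\frac12]$ such that $|\Gamma(\xi')-\Gamma(\xi)|\le c_0$ whenever $|\xi|=\frac12$ and $|\xi'-\xi|\le\varepsilon$. Set
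\[
l=\frac{\varepsilon^2}{C_0\rho}\le1,\qquad I=[\rho,\rho+l]\subset[\rho,2\rho].
\]
By the Cauchy--Schwarz inequality, $\int_I|f'|\le\varepsilon$. Hence $|f|\le1$ and $|\Gamma(f)-\Gamma(f(\rho))|\le c_0$ on $I$.

Let $\chi$ be the tent function of height $1$ on $I$, so that $|\chi'|\le\frac2l$ and $\int_I\chi=\frac l2$. We multiply~\eqref{ode} by $\chi$ and integrate the term containing $f''$ by parts. This gives
\[
\gamma|b|\,c_0\frac l2\le\gamma|b|\,\Bigl|\int_I\chi\,\Gamma(f)\Bigr|
\le\Bigl(\frac{2\rho}l+N-1+\rho\Bigr)\int_I|f'|+\gamma l\le(N+2+\gamma)\frac\rho l .
\]
Therefore $|\mu|<|b|\le K\rho^3$ with $K=2(N+2+\gamma)C_0^2/(\gamma c_0\varepsilon^4)$. This contradicts~\eqref{cond}.
\end{proof}

We now turn to the behavior at infinity. In the remainder of this section, constants may depend on all the parameters of the equation, and we set
\[
\theta=\re\frac1{2a}=\frac1{2|a|^2}>0 .
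\]

\begin{lem}\label{Ltail}
Given $M\ge1$, there exist $R_M\ge1$ and $C_M$ with the following property. If $R\ge R_M$ and $f$ is a solution of~\eqref{ode} on $[0,R]$ such that
\begin{equation}\label{tailhyp}
|v(R)|\le M,\qquad|z(R)|\le MR,
\end{equation}
then $f$ extends to a profile, the limit $L(f)$ exists, and $|L(f)-v(R)|\le C_M/R$.
\end{lem}

\begin{proof}
In the variables~\eqref{vyz}, equation~\eqref{ode} becomes
\[
v'=\frac zr,\qquad z'=-\frac r{2a}z+\frac1r\Bigl[(4\lambda+2-N)z+2\lambda(N-2-2\lambda)v+\frac{\gamma b}ag(v)\Bigr].
\]
Suppose $\theta R_M^2\ge2|4\lambda+2-N|$. On any interval $[R,r_1]$ where $|v|\le M+1$, we have
\begin{equation}\label{zineq}
|z|'\le-\frac\theta2r|z|+\frac Cr\quad\text{a.e.},
\end{equation}
where $C$ depends on $M$ but not on $R$. In particular, $|z|\le\max\{MR,2C/\theta\}$. Dividing~\eqref{zineq} by $r^2$ and integrating by parts, we obtain
\begin{equation}\label{zint}
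\frac\theta2\int_R^{r_1}\frac{|z|}r\,dr\le\frac{|z(R)|}{R^2}+\frac C{2R^2}\le\frac{M+C}R .
\end{equation}
Thus $\int_R^{r_1}|v'|\le C_M/R$ with $C_M=2(M+C)/\theta$. If we also require $R_M>C_M$, then $|v|$ cannot reach the value $M+1$. The solution is therefore global and the above estimates hold for all $r_1>R$, from which the lemma follows.
\end{proof}

Every profile satisfies~\eqref{tailhyp} for some $M$ and all $R\ge1$, so that $L(f)$ is well defined. For fixed $\eta$, let
\[
\Sigma=\{s\ge0;\ f_s\text{ is a profile}\},\qquad\ell(s)=|L(f_s)|\quad\text{for }s\in\Sigma .
\]

\begin{lem}\label{Lproper}
The following properties hold.
\begin{enumerate}[{\rm (i)}]
\item $\Sigma$ is open in $[0,\infty)$ and $\ell$ is continuous on $\Sigma$.
\item For every $A>0$, the set $\{s\in\Sigma;\ \ell(s)\le A\}$ is closed in $[0,\infty)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $s_0\in\Sigma$ and $M=1+\sup_{r\ge1}(|v|+|z|)$, where $v,z$ correspond to $f_{s_0}$. Given $R\ge R_M$, the solution $f_s$ satisfies~\eqref{tailhyp} for $s$ close to $s_0$, by continuous dependence. Thus $s\in\Sigma$, and $\limsup_{s\to s_0}|L(f_s)-L(f_{s_0})|\le2C_M/R$. Letting $R\to\infty$, we obtain~(i).

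To prove~(ii), consider a profile $f$ with $|L(f)|\le A$, and set
\[
H(r)=r^{4\gamma-N}F(r)=\frac14|v|^2+\frac1{r^2}\re(ay\overline v).
\]
It follows from~\eqref{flux} and Young's inequality that
\[
H'=r^{-3}\bigl[|y|^2+\gamma|v|^{\alpha+2}+(4\gamma-N)\re(ay\overline v)\bigr]\ge r^{-3}\Bigl[\frac12|y|^2-C\Bigr],
\]
with $C$ independent of $f$. Moreover, $H(r)\to\frac14|L(f)|^2$ as $r\to\infty$. Also $F'\ge-\gamma r^{N-1}$ by~\eqref{flux}, so that $H(1)=F(1)\ge-\gamma/N$. Consequently,
\[
\sup_{r\ge1}H(r)\le C_A\qquad\text{and}\qquad\int_1^\infty r^{-3}|y|^2\,dr\le C_A,
\]
where $C_A$ depends on $f$ only through $A$. By the second estimate, every interval $[R,2R]$ with $R\ge1$ contains a point $r$ at which $|y|\le r\,(C_A/\log2)^{1/2}$. At this point the first estimate gives $\frac14|v|^2\le C_A+|a|(C_A/\log2)^{1/2}|v|$. Hence there exists $M\ge1$, independent of $f$ and $R$, such that
\begin{equation}\label{goodpt}
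|v(r)|\le M\quad\text{and}\quad|z(r)|\le Mr\qquad\text{for some }r\in[R,2R].
\end{equation}

Let now $s_n\in\Sigma$ satisfy $\ell(s_n)\le A$ and $s_n\to s$. By Lemma~\ref{LKO}, the functions $f_{s_n}$ are uniformly bounded on compact subsets of $(0,\infty)$. They converge to $f_s$ on its interval of existence, so $f_s$ is global. We apply~\eqref{goodpt} to $f_{s_n}$ with $R=R_M$ and pass to the limit along a subsequence. It follows that $f_s$ satisfies~\eqref{tailhyp} at some point of $[R_M,2R_M]$. Thus $s\in\Sigma$ by Lemma~\ref{Ltail}, and $\ell(s)\le A$ by~(i).
\end{proof}

For $\eta=0$, equation~\eqref{ode} has the solution $f\equiv1$, which is not a profile. Our last lemma produces a profile close to it.

\begin{lem}\label{Lsecond}
For all $\nu,\mu\in\R$ there exist $\eta\in[-1,1]$ and $s>0$ such that $f_s$ is a profile, $L(f_s)\ne0$ and $|f_s(\rho)|>\frac12$, where $\rho=|a|$.
\end{lem}

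\begin{proof}
Define real numbers $c_1$ and $\eta_1$ by $c_1=-2N\re(ab)$ and $\gamma\eta_1=2N\im(ab)+\mu c_1$, so that
\begin{equation}\label{c1}
-bc_1+i\gamma\eta_1=2Nab.
\end{equation}
Given a small $\varepsilon>0$, let $f$ be the solution of~\eqref{ode} with $f(0)=1+\varepsilon c_1$ and $\eta=\varepsilon\eta_1$. The derivative $\varphi$ of $f$ with respect to $\varepsilon$ at $\varepsilon=0$ satisfies
\[
a\Bigl(\varphi''+\frac{N-1}r\varphi'\Bigr)+\frac r2\varphi'-b\re\varphi+i\gamma\eta_1=0,\qquad\varphi(0)=c_1,\quad\varphi'(0)=0 .
\]
By~\eqref{c1}, the solution of this problem is $\varphi=c_1-br^2$. Therefore, for every fixed $R$,
\begin{equation}\label{expand}
f=1+\varepsilon(c_1-br^2)+o(\varepsilon)\quad\text{in }C^1([0,R])\text{ as }\varepsilon\downarrow0 .
\end{equation}
In particular $f(0)>0$, $|\eta|\le1$ and $|f(\rho)|>\frac12$ for $\varepsilon$ small.

To follow $f$ up to infinity, we construct an invariant region. Where $f\ne0$, set
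\[
n=|f|^\alpha,\qquad m=1-n,\qquad Y=\frac{rf'}{2f},\qquad E=Y+\gamma(bm+i\eta).
\]
Dividing~\eqref{ode} by $f$, we obtain $Y'=-\frac r{2a}E-\frac1r[(N-2)Y+2Y^2]$, and so
\begin{equation}\label{mE}
m'=-\frac{2\alpha}rn\re Y,\qquad E'=-\frac r{2a}E-\frac1r\bigl[(N-2)Y+2Y^2+2bn\re Y\bigr].
\end{equation}
Consider the conditions
\begin{equation}\label{cone}
|\eta|<m<1,\qquad|E|<\frac\gamma2m .
\end{equation}
They imply $-\frac32\gamma m\le\re Y\le-\frac12\gamma m$ and $|Y|\le\gamma(|b|+2)m$. Thus, as long as~\eqref{cone} holds, we deduce from~\eqref{mE} that
\begin{equation}\label{coneineq}
\frac{nm}r\le m'\le\frac{3nm}r,\qquad|E|'\le-\theta r|E|+\frac{C_1m}r\quad\text{a.e.},
\end{equation}
where $C_1$ depends only on $N,\alpha,\mu$. We fix $R\ge1$ such that
\[
\theta\gamma R^2>2C_1\qquad\text{and}\qquad R^2-c_1>4N|ab|+\gamma|\eta_1| .
\]
By~\eqref{expand} and~\eqref{c1},
\[
m(R)=\alpha\varepsilon(R^2-c_1)+o(\varepsilon),\qquad E(R)=2Nab\,\varepsilon+o(\varepsilon),
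\]
so that~\eqref{cone} holds at $r=R$ if $\varepsilon$ is small enough. We fix such an $\varepsilon$.

We claim that $f$ is global and that~\eqref{cone} holds for all $r\ge R$. Indeed, while~\eqref{cone} holds, $m$ is increasing and $n(R)(R/r)^3\le n\le1$ by~\eqref{coneineq}. Hence $f$ can neither blow up nor vanish, and the inequalities $|\eta|<m<1$ persist. At a first point where $|E|=\frac\gamma2m$ we would have
\[
\Bigl(|E|-\frac\gamma2m\Bigr)'\le m\Bigl(-\frac{\theta\gamma r}2+\frac{C_1}r\Bigr)<0,
\]
which is impossible. The claim follows.

Finally, \eqref{coneineq} gives $(m/n)'=m'/n^2\ge m/(nr)$, so that $n\le C/r$. Arguing as in~\eqref{zint}, we also deduce from~\eqref{coneineq} that $\int_R^\infty|E|\,\frac{dr}r<\infty$. Since
\[
\frac{rv'}v=2\lambda+2Y=2(E+\gamma bn),
\]
the function $v'/v$ is integrable on $(R,\infty)$ and $rv'/v$ is bounded. Therefore $v$ has a finite, nonzero limit, and $z=rv'$ is bounded.
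\end{proof}

\begin{proof}[Proof of Theorem~$\ref{Tss}$]
Let $K$ be given by Lemma~\ref{Lgap}, and let $\eta$ and $s=s_2$ be given by Lemma~\ref{Lsecond}. Since $f_0\equiv0$, we have $0\in\Sigma$ and $\ell(0)=0$. By Lemma~\ref{Lproper}~(i), the connected component of $0$ in $\Sigma$ is an interval $[0,s_*)$. The continuous function $s\mapsto|f_s(\rho)|$ vanishes at $0$ and, by Lemma~\ref{Lgap}, does not take the value $\frac12$ on $\Sigma$. It is therefore less than $\frac12$ on $[0,s_*)$. This shows that $s_*\le s_2<\infty$.

Since $s_*\notin\Sigma$, Lemma~\ref{Lproper}~(ii) implies that $\ell(s)\to\infty$ as $s\uparrow s_*$. As $\ell(s_2)>0$, there exists $s_1\in(0,s_*)$ such that $\ell(s_1)=\ell(s_2)$. Equation~\eqref{ode} is invariant under multiplication by constants of modulus one, so the functions $f^j=\ell(s_j)L(f_{s_j})^{-1}f_{s_j}$ have the required properties.
\end{proof}

\section{The effect of the linear term}\label{sK}

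We now show that any self-similar solution can be corrected, without changing its initial value, so as to solve~\eqref{CGL} with $\kappa\ne0$. The solution may be unstable or degenerate. We write $S(t)=S_{\R^N}(t)$ and
\[
p(t,x)=(t+|x|^2)^{-\gamma}.
\]

\begin{prop}\label{Pk}
Let $\alpha>\frac2N$ and $\kappa\in\R$, and let $U$ be given by~\eqref{ss}, where $f$ is a profile. There exist $T\in(0,1]$, $\beta\in(\frac12,1)$, $C>0$ and a classical solution $W$ of $W_t=a\Delta W-bg(W)+\kappa W$ on $(0,T)\times\R^N$ such that
\begin{equation}\label{Wbd}
|W-U|\le Ct^\beta p,\qquad|\nabla(W-U)|\le Ct^{\beta-\frac12}p .
\end{equation}
\end{prop}

Let $\Ad(t,x)$ be the $\R$-linear map $-bg'(U(t,x))$. By~\eqref{Ubd}, $|\Ad|\le C(t+|x|^2)^{-1}$. Since $U(4^nt,2^nx)=4^{-n\lambda}U(t,x)$ for $n\in\Z$, we also have
\begin{equation}\label{Ascal}
\Ad(4^nt,2^nx)(4^{-n\lambda}\xi)=4^{-n(\lambda+1)}\Ad(t,x)\xi,\qquad\xi\in\C .
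\end{equation}
For a function $w$ on $(0,1]\times\R^N$ we set $\|w\|_\beta=\sup|w|/(t^\beta p)$. We begin by solving the linearized equation.

\begin{lem}\label{Llin}
There exist $\beta\in(\frac12,1)$, $C>0$ and an $\R$-linear map $\mathcal G$ with the following property. If $h$ is measurable and $\|th\|_\beta<\infty$, then $w=\mathcal Gh$ is continuous on $(0,1]\times\R^N$, $\|w\|_\beta\le C\|th\|_\beta$, and
\begin{equation}\label{lin}
w(t)=\int_0^tS(t-s)(\Ad w+h)(s)\,ds,\qquad0<t\le1 .
\end{equation}
\end{lem}

\begin{proof}
Let $X$ be the real Banach space of continuous functions $\varphi:\R^N\to\C$ such that $\|\varphi\|_X=\sup|\varphi|/p(1,\cdot)<\infty$. Let $\varphi\in X$, and let $k$ be measurable on $[1,4]\times\R^N$ with $\|k\|=\sup|k|/p(1,\cdot)<\infty$. Since $\Ad$ is bounded for $t\ge1$, Picard iteration and Lemma~\ref{LA1} show that the equation
\begin{equation}\label{cell}
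w(t)=S(t-1)\varphi+\int_1^tS(t-s)(\Ad w+k)(s)\,ds,\qquad1\le t\le4,
\end{equation}
has a unique bounded continuous solution, and that $|w|\le C(\|\varphi\|_X+\|k\|)\,p(1,\cdot)$. We define bounded linear maps $P$ and $Q$, with values in $X$, by
\[
4^\lambda w(4,2\,\cdot)=P\varphi+Qk .
\]

Let $P_0\varphi=4^\lambda(S(3)\varphi)(2\,\cdot)$. Then $P_0^n\varphi=4^{n\lambda}(S(4^n-1)\varphi)(2^n\,\cdot)$, and Lemma~\ref{LA1} implies that $\sup_n\|P_0^n\|<\infty$. Hence the spectral radius of $P_0$ is at most $1$. Next, if $k=0$ then $|\Ad w|\le C\|\varphi\|_X(1+|x|^2)^{-\gamma-1}$. It follows from~\eqref{cell} and Lemma~\ref{LA1} that
\[
|(P-P_0)\varphi|\le C\|\varphi\|_X(1+|x|^2)^{-\gamma-1},\qquad|\nabla(P-P_0)\varphi|\le C\|\varphi\|_X .
\]
By Ascoli's theorem, $P-P_0$ is compact on $X$. The analytic Fredholm theorem now shows that the spectrum of the complexification of $P$ is discrete in $\{|\zeta|>1\}$. We may thus choose $\beta\in(\frac12,1)$ such that the circle $\{|\zeta|=4^\beta\}$ lies in the resolvent set. Near this circle, the resolvent has a Laurent expansion $(\zeta-P)^{-1}=\sum_{l\in\Z}G_l\,\zeta^{-l-1}$. The operators $G_l$ commute with conjugation, so they act on $X$, and they satisfy
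\begin{equation}\label{Green}
\sum_{l\in\Z}4^{-\beta l}\|G_l\|<\infty,\qquad G_{l+1}-PG_l=\begin{cases}I&l=-1\\0&l\ne-1.\end{cases}
\end{equation}

Given $h$ and $n\le-1$, let $h_n(t,x)=4^{n(\lambda+1)}h(4^nt,2^nx)$ for $1\le t\le4$, so that $\|h_n\|\le C4^{\beta n}\|th\|_\beta$. For $n\le0$, set
\[
\varphi_n=\sum_{j\le-1}G_{n-1-j}\,Qh_j .
\]
By~\eqref{Green}, $\|\varphi_n\|_X\le C4^{\beta n}\|th\|_\beta$, and $\varphi_{n+1}=P\varphi_n+Qh_n$ for $n\le-1$. Let $w_n$ be the solution of~\eqref{cell} with $\varphi=\varphi_n$ and $k=h_n$, and define $w=\mathcal Gh$ by
\[
w(4^nt,2^nx)=4^{-n\lambda}w_n(t,x),\qquad1\le t\le4,\quad n\le-1 .
\]
The recursion for $\varphi_n$ means that these pieces match at the times $4^n$. Thus $w$ is continuous, and $\|w\|_\beta\le C\|th\|_\beta$. Using~\eqref{Ascal}, we see that
\[
w(t)=S(t-\tau)w(\tau)+\int_\tau^tS(t-s)(\Ad w+h)(s)\,ds,\qquad0<\tau<t\le1 .
\]
By Lemma~\ref{LA1}, the first term on the right is bounded by $C\tau^\beta p(t)$ and the integrand by $Cs^{\beta-1}p(t)$. Letting $\tau\downarrow0$, we obtain~\eqref{lin}.
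\end{proof}

\begin{proof}[Proof of Proposition~$\ref{Pk}$]
We look for $W=U+w$ with $w=\mathcal Gh(w)$, where
\[
h(w)=1_{\{t\le T\}}\bigl(\kappa(U+w)-b\,[g(U+w)-g(U)-g'(U)w]\bigr).
\]
Let $\sigma=\min\{\alpha,1\}$. If $|\xi|\le t^\beta p$ and $t\le1$, then by~\eqref{Ubd}
\[
|g'(U+\xi)-g'(U)|\le Cp^{\alpha-\sigma}|\xi|^\sigma\le Ct^{\beta\sigma}p^\alpha\le Ct^{\beta\sigma-1}.
\]
Therefore, if $\|w\|_\beta,\|\widetilde w\|_\beta\le1$, then
\[
\|t(h(w)-h(\widetilde w))\|_\beta\le CT^{\beta\sigma}\|w-\widetilde w\|_\beta,\qquad\|th(0)\|_\beta\le CT^{1-\beta}.
\]
For $T$ small, the map $w\mapsto\mathcal Gh(w)$ is thus a strict contraction of the set of continuous functions with $\|w\|_\beta\le1$. Let $w$ be its fixed point. By~\eqref{lin} and the equation for $U$, the function $W=U+w$ is a regular solution on $(0,T]$, hence a classical one. The first estimate in~\eqref{Wbd} is clear. Since $|\Ad w+h(w)|\le Ct^{\beta-1}p$, we deduce from~\eqref{lin} and Lemma~\ref{LA1} that
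\[
|\nabla w(t)|\le Cp(t)\int_0^t(t-s)^{-\frac12}s^{\beta-1}\,ds,
\]
which is the second estimate.
\end{proof}

\section{Localization of singular solutions}\label{sLoc}

In this section, we cut off a solution which is singular at $(t,x)=(0,0)$ and correct it by a bounded function. The argument is adapted from~\cite[Section~4]{CDNW}, where it is carried out for the real equation $u_t=\Delta u+|u|^\alpha u$. We replace the weight of~\cite{CDNW}, which is built from nested cut-off functions, by a polynomial.

We identify $\T^N$ with the cube $(-\frac12,\frac12]^N$ and write $B_r=\{|x|<r\}$. We fix $\delta>0$ such that $B_{3\delta}\subset\Omega$, and $\psi\in C^\infty_{\mathrm c}(B_{2\delta})$ such that $0\le\psi\le1$ and $\psi=1$ on $B_\delta$.

\begin{thm}\label{Tloc}
Let $W$ be a classical solution of $W_t=a\Delta W-bg(W)+\kappa W$ on $(0,T_0)\times B_{3\delta}$. Suppose that
\begin{equation}\label{typeI}
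|W(t,x)|^\alpha\le\frac{C_W}{t+|x|^2}
\end{equation}
and that $\nabla W$ is bounded on $(0,T_0)\times(B_{2\delta}\setminus B_\delta)$. Let $1\le q<\infty$, and let $w_0\in L^q(\Omega)\cap L^\infty(\Omega)$ vanish on $B_\delta$. Then there exist $T\in(0,T_0)$ and
\[
w\in L^\infty((0,T)\times\Omega)\cap C([0,T],L^q(\Omega))
\]
such that $w(0)=w_0$ and $u=\psi W+w$ is a regular solution on $(0,T]$.
\end{thm}

No smallness of $C_W$ is assumed. The gain of a factor $1/m$ in the following lemma takes its place. Let $M$ and $D$ be the constants of Lemma~\ref{LA2}. Given an integer $m\ge1$, we set
\[
\Lambda=1+4D(N+2m),\qquad\varrho(t,x)=\Lambda t+|x|^2,\qquad\Theta=\min\{\varrho^m,1\}.
\]

\begin{lem}\label{Lbar}
Let $0<t\le\frac2{m\Lambda}$.
\begin{enumerate}[{\rm (i)}]
\item If $0\le s\le t$ and $|\varphi|\le\Theta(s)$ on $\Omega$, then $|S_\Omega(t-s)\varphi|\le M\Theta(t)$ on $\Omega$.
\item If $|h(s,x)|\le\Theta(s,x)/(s+|x|^2)$ on $(0,t)\times\Omega$, then
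\[
\Bigl|\int_0^tS_\Omega(t-s)h(s)\,ds\Bigr|\le\frac{2M}m\,\Theta(t)\quad\text{on }\Omega .
\]
\end{enumerate}
\end{lem}

\begin{proof}
On $\R^N$ we have
\[
(\partial_t-D\Delta)\varrho^m\ge m\bigl(\Lambda-D(2N+4m)\bigr)\varrho^{m-1}\ge\frac{m\Lambda}2\varrho^{m-1}.
\]
Duhamel's formula for the polynomial $\varrho^m$ therefore yields
\begin{equation}\label{super}
e^{D(t-s)\Delta}\varrho^m(s)\le\varrho^m(t),\qquad\int_0^te^{D(t-s)\Delta}\Lambda\varrho^{m-1}(s)\,ds\le\frac2m\varrho^m(t).
\end{equation}
In case~(i), $|\varphi|\le\min\{\varrho^m(s),1\}$. In case~(ii), $|h|\le\Lambda\Theta/\varrho\le\Lambda\min\{\varrho^{m-1},1\}$. These bounds are nondecreasing in $|x|$, so they hold on all of $\R^N$ for the extensions of $\varphi$ and $h$ described in Lemma~\ref{LA2}. (For the torus, note that $\operatorname{dist}(x,\Z^N)\le|x|$.) Both assertions now follow from Lemma~\ref{LA2}, \eqref{super} and the inequality $\Lambda t\le\frac2m$.
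\end{proof}

\begin{proof}[Proof of Theorem~$\ref{Tloc}$]
The equation for $w$ is $w_t-a\Delta w=\Md w$, where
\begin{gather*}
\Md w=h_0+\kappa w-b\,[g(\psi W+w)-g(\psi W)],\\
h_0=b\,[\psi g(W)-g(\psi W)]+a\,(2\nabla\psi\cdot\nabla W+W\Delta\psi).
\end{gather*}
The function $h_0$ is bounded and vanishes outside $B_{2\delta}\setminus B_\delta$. By~\eqref{typeI}, if $|w|,|\widetilde w|\le B$ for some constant $B$, then
\begin{equation}\label{Mlip}
|\Md w-\Md\widetilde w|\le\Bigl(\frac{C_1 1_{B_{2\delta}}}{t+|x|^2}+C_2\Bigr)|w-\widetilde w|,
\end{equation}
where $C_1=2^\alpha(\alpha+1)|b|\,C_W$ and $C_2=|\kappa|+2^\alpha(\alpha+1)|b|\,B^\alpha$. Note that $C_1$ does not depend on $B$.

We choose the parameters in the following order. First we fix $m\ge8MC_1$. Since $w_0$ and $h_0$ are bounded and vanish on $B_\delta$, there exists $B_0>0$ such that $|w_0|\le B_0\Theta(0)$ and $|h_0|\le B_0\Theta$. We set $B=4MB_0$. Lastly we fix $T<\min\{1,T_0,\frac2{m\Lambda}\}$ such that $MC_2T\le\frac14$. The set
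\[
\Ens=\{w\in L^\infty((0,T)\times\Omega);\ |w|\le B\Theta\}
\]
is complete for the distance $\mathrm d(w,\widetilde w)=\|(w-\widetilde w)/\Theta\|_{L^\infty}$. For $w\in\Ens$, let
\[
\Phi(w)(t)=S_\Omega(t)w_0+\int_0^tS_\Omega(t-s)\Md w(s)\,ds .
\]
Lemma~\ref{Lbar} and~\eqref{Mlip} give $|\Phi(0)|\le MB_0(1+T)\Theta\le\frac B2\Theta$ and
\[
\mathrm d(\Phi(w),\Phi(\widetilde w))\le\Bigl(\frac{2MC_1}m+MC_2T\Bigr)\mathrm d(w,\widetilde w)\le\frac12\mathrm d(w,\widetilde w).
\]
Thus $\Phi$ maps $\Ens$ into itself and has a fixed point $w\in\Ens$.

Since $\Theta\le\Lambda(t+|x|^2)$, it also follows from~\eqref{Mlip} that
\begin{equation}\label{MLq}
|\Md\widetilde w|\le C1_{B_{2\delta}}+C_2|\widetilde w|\qquad\text{for all }\widetilde w\in\Ens .
\end{equation}
As $MC_2T\le\frac14$, the iterates $\Phi^n(0)$ are therefore bounded in $L^\infty((0,T),L^q(\Omega))$. By Fatou's lemma $w$ belongs to this space, and so does $\Md w$ by~\eqref{MLq}. The identity $w=\Phi(w)$ then shows that $w\in C([0,T],L^q(\Omega))$ and $w(0)=w_0$.

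Finally, $\psi W$ is $C^1$ in $t>0$, $C^2$ in $x$, and compactly supported in $B_{2\delta}$. It satisfies
\[
(\partial_t-a\Delta)(\psi W)=\kappa u-bg(u)-\Md w .
\]
Adding Duhamel's formulas for $\psi W$ and for $w$ on $[\tau,t]$, we obtain~\eqref{mild}.
\end{proof}

\section{Nonuniqueness}\label{sNU}

\begin{proof}[Proof of Theorem~$\ref{T2}$]
Let $K$, $\eta$, $f^1$ and $f^2$ be given by Theorem~\ref{Tss}, and set
\[
c=\gamma^\gamma L(f^1)=\gamma^\gamma L(f^2),\qquad\omega=2\im\lambda,\qquad\ell_j=\gamma^\gamma|f^j(0)| .
\]
Let $U^j$ be the self-similar solution with profile $f^j$, and let $W^j$ be the corresponding solution given by Proposition~\ref{Pk}. By~\eqref{Ubd} and~\eqref{Wbd}, $W^j$ satisfies the assumptions of Theorem~\ref{Tloc}; here we use that $\beta>\frac12$. Moreover, $|W^j|\le C|x|^{-2\gamma}$, and by~\eqref{Uinit}, $W^j(t,x)\to c|x|^{-2\lambda}$ as $t\downarrow0$ for every $x\ne0$.

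After a translation we may assume $x_0=0$. Choose $\delta$ so that $u_0=c|x|^{-2\lambda}$ on $B_{3\delta}\subset\Omega$. Then $w_0=u_0-c\,\psi|x|^{-2\lambda}$ belongs to $L^q(\Omega)\cap L^\infty(\Omega)$ and vanishes on $B_\delta$. Theorem~\ref{Tloc} provides regular solutions $u^j=\psi W^j+w^j$ on a common interval $(0,T]$. Since $2\gamma q<N$, dominated convergence shows that $\psi W^j$ extends to an element of $C([0,T],L^q(\Omega))$, equal to $c\,\psi|x|^{-2\lambda}$ at $t=0$. Hence $u^j\in C([0,T],L^q(\Omega))$ and $u^j(0)=u_0$. Lastly, $w^j$ is bounded, so that by~\eqref{Wbd}
\[
t^\gamma|u^j(t,0)-U^j(t,0)|\le C(t^\beta+t^\gamma).
\]
As $t^\gamma|U^j(t,0)|=\ell_j$, this proves~\eqref{sep}.
\end{proof}

\begin{proof}[Proof of Theorem~$\ref{T1}$]
Since $\alpha>\frac4N$, we may take $q=2$ in Theorem~\ref{T2}. Let $u_0,u^1,u^2$ be as in that theorem. For every $\tau>0$, $u^j$ is bounded on $[\tau,T]\times\Omega$, so that $\kappa u^j-bg(u^j)\in L^\infty((\tau,T),L^2(\Omega))$. By~\eqref{mild} and the variational theory of linear parabolic equations, $u^j\in L^2((\tau,T),V)$ and~\eqref{energy} holds on $[\tau,T]$. Letting $\tau\downarrow0$ and using $u^j\in C([0,T],L^2(\Omega))$, we obtain
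\[
u^j\in L^2((0,T),V)\cap L^{\alpha+2}((0,T)\times\Omega).
\]
We continue $u^j$ for $t\ge T$ by a global weak solution with initial value $u^j(T)$, whose existence was recalled in the introduction. This gives two global weak solutions with initial value $u_0$, and they are distinct by~\eqref{sep}.

It remains to prove density. Let $\varphi\in C^\infty_{\mathrm c}(\Omega)$ and $x_0\in\Omega$. Let $\psi_\varepsilon$ be a smooth function with values in $[0,1]$, equal to $1$ for $|x-x_0|\le\varepsilon$ and to $0$ for $|x-x_0|\ge2\varepsilon$. For $\varepsilon$ small, Theorem~\ref{T2} applies to
\[
u_0=(1-\psi_\varepsilon)\varphi+c\,\psi_\varepsilon|x-x_0|^{-\frac2\alpha-i\omega},
\]
and these initial values converge to $\varphi$ in $L^2(\Omega)$ as $\varepsilon\to0$.
\end{proof}

\begin{rem}\label{R1}
We close with three observations.
\begin{enumerate}[{\rm (i)}]
\item The case $\nu=0$ is allowed. Equation~\eqref{CGL} is then a dissipative system of two reaction--diffusion equations with equal diffusion coefficients, and
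\[
\partial_t|u|^2\le\Delta|u|^2-2|u|^{\alpha+2}+2\kappa|u|^2 .
\]
By the maximum principle, every bounded initial value produces a global classical solution, whatever $\mu$ is. The nonuniqueness in Theorem~\ref{T1} thus occurs even for equations whose regular solutions never blow up.

\item The assumption $\alpha>\frac4N$ in Theorem~\ref{T1} is optimal. We recall the argument. If $u,\widetilde u$ are weak solutions and $w=u-\widetilde u$, then
\[
\frac12\frac d{dt}\|w\|_{L^2}^2+\|\nabla w\|_{L^2}^2\le\kappa\|w\|_{L^2}^2+C\bigl(\|u\|_{L^{\alpha+2}}^\alpha+\|\widetilde u\|_{L^{\alpha+2}}^\alpha\bigr)\|w\|_{L^{\alpha+2}}^2 .
\]
If $\alpha\le\frac4N$, then $\|w\|_{L^{\alpha+2}}\le C\|w\|_{L^2}^{1-\vartheta}\|w\|_{H^1}^\vartheta$ with $\vartheta=\frac{N\alpha}{2(\alpha+2)}$, and $\frac\alpha{1-\vartheta}\le\alpha+2$. Uniqueness follows from the inequalities of Young and Gronwall.

\item The exponent $\frac{N\alpha}2$ in Theorem~\ref{T2} is the scaling-critical one. Above it, the problem is locally well posed in $L^q$ for all $\nu$ and $\mu$; see~\cite{GV2} for the case of $\R^N$.
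\end{enumerate}
\end{rem}

\appendix

\section{The linear equation}\label{sA}

We denote by $e^{t\Delta}$ the heat semigroup on $\R^N$.

\begin{lem}\label{LA1}
Let $D=2|a|^2$. For $t>0$ and $\varphi\in L^\infty(\R^N)$,
\begin{equation}\label{ker}
|S(t)\varphi|+\sqrt t\,|\nabla S(t)\varphi|\le Ce^{Dt\Delta}|\varphi| .
\end{equation}
If $2\gamma<N$, then
\begin{equation}\label{pest}
e^{Dt\Delta}p(s,\cdot)\le Cp(t+s,\cdot)\qquad\text{for all }t,s>0 .
\end{equation}
Moreover, for every $k\ge0$, $e^{Dt\Delta}(1+|x|^2)^{-k}\le C_k(1+|x|^2)^{-k}$ for $0\le t\le3$.
\end{lem}

\begin{proof}
The kernel of $S(t)$ is $(4\pi at)^{-\frac N2}e^{-\frac{|x|^2}{4at}}$, and its modulus is $(4\pi|a|t)^{-\frac N2}e^{-\frac{|x|^2}{4|a|^2t}}$. Estimate~\eqref{ker} follows. If $2\gamma<N$, then $e^{s\Delta}|\cdot|^{-2\gamma}=s^{-\gamma}\phi(\cdot/\sqrt s)$, where $\phi$ is positive and continuous and $|x|^{2\gamma}\phi(x)\to1$ as $|x|\to\infty$. Thus $e^{s\Delta}|\cdot|^{-2\gamma}$ is bounded above and below by constant multiples of $p(s,\cdot)$, and~\eqref{pest} is a consequence of the semigroup property. The last assertion follows from the inequality $1+|x|^2\le2(1+|x-x'|^2)(1+|x'|^2)$.
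\end{proof}

\begin{lem}\label{LA2}
Given a function $\varphi$ on $\Omega$, let $\widetilde\varphi$ be its periodic extension to $\R^N$ if $\Omega=\T^N$, and its extension by zero otherwise. There exist $M,D\ge1$ such that
\[
|S_\Omega(t)\varphi|\le Me^{Dt\Delta}|\widetilde\varphi|\quad\text{on }\Omega
\]
for all $t>0$. For $1\le q<\infty$, $(S_\Omega(t))_{t\ge0}$ is a strongly continuous semigroup on $L^q(\Omega)$ of norm at most $M$.
\end{lem}

\begin{proof}
For $\R^N$ and $\T^N$, this follows from the explicit kernel. For a domain, we use the Gaussian bound for complex times: in any sector $|\arg\zeta|\le\vartheta_0<\frac\pi2$, the kernel of the Dirichlet semigroup $e^{\zeta\Delta_\Omega}$ is bounded in modulus by $C|\zeta|^{-\frac N2}e^{-|x-x'|^2/(C|\zeta|)}$, and this semigroup is holomorphic and strongly continuous on $L^q(\Omega)$. See~\cite[Section~3.4]{Davies} and~\cite[Chapter~7]{Ouhabaz}. It suffices to take $\zeta=at$.
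\end{proof}

\end{document}
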